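\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Par}{\mathsf P}
\newcommand{\KL}{\mathrm{KL}}
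\newcommand{\inj}{\mathrm{inj}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\de}{\,\mathrm d}

\title{Tight Memory-Bounded Hardness for Optimizing\\ Mean Field Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximate message passing optimizes the Hamiltonian of a spherical or Ising mixed $p$-spin glass up to an explicit energy $\ALG$, which is often smaller than the ground state energy. The main evidence that $\ALG$ is a computational threshold consists of lower bounds for algorithms that are stable under perturbations of the disorder.

We prove a tight lower bound with no stability assumption. Let the disorder coefficients be presented in random order. An algorithm that makes $P$ passes over them with $S$ bits of memory, where $P^4(S+N)\le cN^2$, exceeds $\ALG+\eps$ with probability at most $e^{-cN}$. The algorithm may perform arbitrary computations, and the mixture may contain odd interactions. Message passing needs only $O(1)$ passes and $O(N\log N)$ bits. The same lower bound holds for Turing machines with slightly superlinear time and subquadratic space. The proof does not use an overlap gap property. We show instead that any low-communication protocol can be augmented so that the disorder stays Gaussian in the directions it has not explored, and we bound the resulting martingale by the Parisi functional.
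\end{abstract}

\tableofcontents

\section{Introduction}

Many random optimization problems appear to have a sharp computational threshold. Simple algorithms reach a certain objective value, and no known efficient method improves on it, although better solutions exist. For mean field spin glasses this value is known explicitly. Huang and Sellke \cite{HS21} showed that it is exactly the limit of algorithms with Lipschitz dependence on the input.

Such a theorem leaves open whether the threshold belongs to the problem or to the stability assumption. The concern is real: Gaussian elimination solves random XORSAT, and shortest paths are easy to find despite an overlap gap \cite{LS24}. Lower bounds against all polynomial-time algorithms are out of reach. One can still ask for the exact threshold in a model of computation that is defined by its resources alone and that contains the best known algorithms. We obtain it for algorithms with bounded memory.

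Fix $\bar p\ge2$, coefficients $\gamma_2,\dots,\gamma_{\bar p}\ge0$ which are not all zero, and $h\ge0$. Let $G=(G^{(p)})_{2\le p\le\bar p}$ consist of tensors $G^{(p)}\in(\R^N)^{\otimes p}$ with i.i.d.\ standard Gaussian entries. The Hamiltonian and its mixture function are
\[
H_N(\sigma)=h\la\one,\sigma\ra+\sum_{p=2}^{\bar p}\frac{\gamma_p}{N^{(p-1)/2}}\la G^{(p)},\sigma^{\otimes p}\ra,
\qquad
\xi(t)=\sum_{p=2}^{\bar p}\gamma_p^2t^p.
\]
The \emph{spherical} model optimizes $H_N$ over the sphere of radius $\sqrt N$, and the \emph{Ising} model over $\{-1,1\}^N$. We allow outputs in the convex hull $\cK$ of the domain, which only strengthens our lower bounds. The input $G$ has $n=\sum_pN^p$ coefficients.

\subsection{$\OPT$, $\ALG$, and the Parisi Functional}

Let $\zeta:[0,1)\to[0,\infty)$ be a step function, and let $\Phi_\zeta$ solve the Parisi PDE
\begin{equation}\label{eq:pde}
\partial_t\Phi+\tfrac12\xi''(t)\big(\partial_{xx}\Phi+\zeta(t)(\partial_x\Phi)^2\big)=0
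\end{equation}
with $\Phi_\zeta(1,x)=|x|$. For $B>\int_0^1\xi''\zeta$, let $B_\zeta(t)=B-\int_t^1\xi''\zeta$. The Ising and spherical Parisi functionals are
\begin{align*}
\Par^{\rm Is}(\zeta)&=\Phi_\zeta(0,h)-\frac12\int_0^1t\xi''(t)\zeta(t)\de t,\\
\Par^{\rm Sp}(B,\zeta)&=\frac12\bigg[\frac{h^2}{B_\zeta(0)}+\int_0^1\Big(\frac{\xi''(t)}{B_\zeta(t)}+B_\zeta(t)\Big)\de t\bigg].
\end{align*}
The limit $\OPT$ of the maximum of $H_N/N$ is the infimum of the relevant functional over nondecreasing $\zeta$ \cite{Tal06,Pan14,AC17,CS17}. The algorithmic threshold drops the monotonicity constraint:
\[
\ALG^{\rm Is}=\inf_\zeta\Par^{\rm Is}(\zeta),\qquad \ALG^{\rm Sp}=\inf_{B,\zeta}\Par^{\rm Sp}(B,\zeta).
\]
We write $\ALG$ for whichever applies. In \cite{AMS21,HS21} these infima range over a larger space $\mathcal L$ of nonnegative functions. The values agree, because step functions are dense in $\mathcal L$ for the norm of $L^1(\xi''\de t)$ and both functionals are continuous in this norm (see \cite[Proposition 6.1(c)]{AMS21} for the Ising case). For the pure spherical model $\xi(t)=t^p$ with $h=0$ and $p\ge3$, one has $\ALG=2\sqrt{(p-1)/p}<\OPT$.

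Following \cite{Sub21,Mon19}, approximate message passing (AMP) was shown to attain $\ALG$.

\begin{theorem}[\cite{AMS21,Sel21}]\label{thm:amp}
In the Ising case, assume that the infimum of $\Par^{\rm Is}$ over $\mathcal L$ is attained. For every $\eps>0$, an AMP algorithm with $O_\eps(1)$ iterations finds $\sigma\in\cK$ such that $H_N(\sigma)/N\ge\ALG-\eps$ with probability $1-o(1)$.
\end{theorem}

\subsection{Hardness without Stability}

A \emph{$P$-pass streaming algorithm with memory $S$} reads the $n$ coefficients $P$ times in a fixed order, and holds a state in $\{0,1\}^S$. After reading a coefficient it replaces the state by an arbitrary measurable function of the state, the coefficient, the current time, and a random seed. Its output is an arbitrary $\cK$-valued measurable function of the final state and the seed. Neither the seed nor the work done in an update counts toward the memory.

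We consider two orders. The \emph{random order} is uniform, independent of $G$, and known to the algorithm in advance. The \emph{diagonal order} sorts the coefficients $G^{(p)}_{i_1\dots i_p}$ by $i_1+\dots+i_p \bmod N$, breaking ties arbitrarily.

\begin{theorem}\label{thm:stream}
Consider a spherical or Ising model, with the random or the diagonal order. For every $\eps>0$ there is $c=c(\xi,h,\eps)>0$ such that the following holds for all large $N$. If
\[
P^4(S+N)\le cN^2,
\]
then the output $\sigma$ of any $P$-pass streaming algorithm with memory $S$ satisfies
\[
\PP\big[H_N(\sigma)/N\ge\ALG+\eps\big]\le e^{-cN}.
\]
\end{theorem}

One evaluation of $\nabla H_N$ takes a single pass and $N$ accumulators. AMP iterations are Lipschitz on an event of high probability \cite[Section 8]{HS21}, so $O(\log N)$ bits of precision suffice for Theorem~\ref{thm:amp}. The two theorems therefore match.

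\begin{corollary}
Suppose $P\to\infty$, $S/(N\log N)\to\infty$ and $P^4S=o(N^2)$. In the Ising case, make the assumption of Theorem~\ref{thm:amp}. Then $\ALG$ is the supremum of the energies that $P$-pass streaming algorithms with memory $S$ reach with high probability.
\end{corollary}

Thus raising the memory from nearly linear to nearly quadratic gains nothing, whatever is computed with it. The algorithm may run exhaustive search, Gaussian elimination, lattice reduction or semidefinite programming on anything it has stored. Theorem~\ref{thm:stream} also covers any finite-precision first-order method that stores $O(N\log N)$ bits and runs for $o((N/\log N)^{1/4})$ iterations, however chaotic its dependence on $G$. Since $c$ does not depend on $P$ or $S$, taking the best of $e^{cN/2}$ runs does not help.

The input need not be read in one direction. Theorem~\ref{thm:tm} below implies that for each fixed $a>0$, no randomized Turing machine with time $nN^a$ and work space $o(N^{2-4a})$ exceeds $\ALG+\eps$, provided $a<1/4$ and the input tape uses one of the two orders.

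\begin{remark}
We do not rule out all efficient algorithms. Our results do not cover unrestricted random access to $G$, nor the lexicographic order, and we do not determine the largest admissible memory. Some bound on $S$ is needed when $\ALG<\OPT$, since an algorithm that stores $G$ can find the maximum by exhaustive search. The Lipschitz and memory-bounded classes are incomparable, and AMP belongs to both.
\end{remark}

\subsection{Unexplored Directions as a Barrier to Algorithms}

We cut the stream into a constant number of blocks and give each block to a player. The algorithm becomes a protocol in which the players take turns writing the memory state on a blackboard. An observer of the blackboard can compute the conditional expectation $\sqrt N x_t$ of the final output after $t$ turns. We expand the energy along this martingale.

The first-order terms of the expansion involve the increments of the gradient along $x_0,x_1,\dots$. Suppose each increment were a fresh Gaussian vector at the time when $x_t$ is chosen. The observer would then face a stochastic control problem, whose value is at most $\ALG$. The difficulty is that messages are arbitrary functions of the blocks, so the conditional law of $G$ can be far from Gaussian.

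We repair this by making the players say more. After each message, the speaker checks whether the conditional law of its block is too concentrated on the gradients at some tuple of points. If so, it announces those gradients and checks again. Every such announcement uses up some of the information carried by the messages, so there are few of them. Afterwards the unannounced part of the block is almost Gaussian along every path that the observer might follow next.

It remains to show that the higher-order terms contribute nothing. The speaker's own block is too small a part of $H_N$ to matter. For the other blocks, only the announced part of $G$ contributes. We give the observer a few noisy bits about the output, after which each increment of $x_t$ is spread over order $N$ dimensions. For bounded $P$, the announced part of $G$ has norm of order $\sqrt S$, and its contribution to $H_N/N$ is then of order $\sqrt{S/N}\cdot N^{-1/2}$. This is the origin of the condition $S\ll N^2$.

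\subsection{Related Work}

Hardness results for spin glass optimization have mostly used the overlap gap property of Gamarnik and Sudan \cite{GS14}. Its branching version gives tight bounds for overlap concentrated algorithms in even models \cite{HS21} and in multi-species spherical models \cite{HS23}. Tight Lipschitz bounds have recently been obtained for perceptron models \cite{HSS26} and random polynomial equations \cite{MS26}. For low-degree polynomials, \cite{GJW20,HS25} rule out energies near $\OPT$, and \cite{Sel25} gives a tight bound for constant degree in pure spherical models. All of these arguments rely on stability of the algorithm.

Celentano, Montanari and Wu \cite{CMW20} proved that AMP is optimal for estimation among first-order methods with a bounded number of iterations. Dudeja and Hsu \cite{DH24} used communication complexity to prove tradeoffs between memory, passes and sample size for tensor PCA, at the level of polynomial orders. Streaming lower bounds for Max-Cut \cite{KK19,FMW25} concern memory sublinear in the number of variables. To our knowledge, no earlier result locates the exact energy threshold of a spin glass for all algorithms with given time and memory.

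Our proof borrows three ideas. The announcements are a Gaussian analogue of the density-restoring partitions of query-to-communication lifting \cite{GLMWZ16,GPW17}, with linear projections in place of coordinates. The noisy bits are a form of pinning \cite{Mon08,Eld20}. The final comparison uses the stochastic control representation of the Parisi PDE due to Auffinger and Chen \cite{AC15}. This comparison was used in \cite{AMS21} to show optimality within a class of AMP algorithms, and related control problems appear in \cite{HSS26}.

\section{The Optimal Energy of Low-Communication Protocols}\label{sec:results}

\subsection{Protocols}

Let $\cI$ be the disjoint union of the sets $[N]^p$ for $2\le p\le\bar p$, so that $G\in\R^\cI$. A \emph{line} is a subset of some $[N]^p$ obtained by fixing all indices but one.

\begin{definition}
A partition of $\cI$ into blocks $B_1,\dots,B_r$ is \emph{$\theta$-spread} if every block meets every line in at most $\theta N$ entries.
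\end{definition}

For an integer $t$, let $j(t)\in[r]$ be its residue modulo $r$.

\begin{definition}
An \emph{$(r,P,S)$-protocol} for this partition has $L=rP$ turns. In turn $t\in[L]$, player $j(t)$ writes a message in $\{0,1\}^S$. The message is a measurable function of the entries of $G$ in $B_{j(t)}$, the earlier messages, and a shared random seed. The output $\sigma\in\cK$ is a measurable function of the messages and the seed.
\end{definition}

\subsection{Main Results}

\begin{theorem}[Main Result]\label{thm:main}
Consider a spherical or Ising model $(\xi,h)$. For every $\eps>0$ there is $\theta>0$ such that for every $r$ there are $c,N_0>0$ with the following property. Let $N\ge N_0$ and $P^4(S+N)\le cN^2$. Then the output of any $(r,P,S)$-protocol for any $\theta$-spread partition satisfies
\[
\PP\big[H_N(\sigma)/N\ge\ALG+\eps\big]\le e^{-cN}.
\]
\end{theorem}

A \emph{two-way algorithm} is defined like a streaming algorithm, except that after each update it moves to the next or the previous coefficient, or halts, as specified by its state.

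\begin{theorem}\label{thm:tm}
Theorem~\ref{thm:stream} also holds for two-way algorithms with memory $S$ that make at most $Pn$ moves.
\end{theorem}

This includes Turing machines with time $Pn$ and work space $O(S)$ whose read-only input tape lists the coefficients to any fixed precision.

\subsection{Notation and Preliminaries}

We write $|\cdot|$ for the Euclidean norm, $\Pi_U$ for orthogonal projection onto a subspace $U$, and $\Pi_i$ for projection onto $\R^{B_i}\subseteq\R^\cI$. The standard Gaussian measure on any subspace is denoted $\mathsf g$. Constants $C$, and those implicit in $O(\cdot)$, depend only on $(\xi,h)$.

For $x$ in the unit ball of $\R^N$, let $\phi(x)=(\gamma_px^{\otimes p})_p\in\R^\cI$. Let $J(x):\R^N\to\R^\cI$ be the derivative of $\phi$ at $x$. Then $\phi(0)=0$, $J(0)=0$, and
\begin{equation}\label{eq:H}
\frac1NH_N(\sqrt Nx)=\frac{h\la\one,x\ra+\la G,\phi(x)\ra}{\sqrt N}.
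\end{equation}
For $T\in\R^\cI$, let $\|T\|_\inj$ be the maximum of $|\la T^{(p)},u_1\otimes\dots\otimes u_p\ra|$ over $p$ and unit vectors $u_k$. Let $\mathbf e_1,\dots,\mathbf e_N$ be the standard basis of $\R^N$.

\begin{lemma}\label{lem:taylor}
Let $x,y$ lie in the unit ball and let $T\in\R^\cI$. Set $\Delta=x-y$, $D=J(x)-J(y)$ and $\rho=\phi(x)-\phi(y)-J(y)\Delta$.
\begin{enumerate}[label=(\alph*)]
\item We have $\|D\|_{\rm op}\le C|\Delta|$ and $|\rho|\le C|\Delta|^2$. Moreover
\[
|\la T,\phi(x)-\phi(y)\ra|\le C\|T\|_\inj|\Delta|,\qquad |\la T,\rho\ra|\le C\|T\|_\inj|\Delta|^2.
\]
\item Suppose $y,T$ are fixed and $x$ is random, with $\E\Delta\Delta^\top\preceq2\lambda I$. Then for all $a\in[N]$,
\[
|\E\rho|\le C\sqrt{\lambda\,\E|\Delta|^2},\qquad \E|\la T,D\mathbf e_a\ra|\le C\sqrt\lambda\,|T|.
\]
\item $|D\mathbf e_a|^2=\xi'(|x|^2)-\xi'(|y|^2)+O\big(|\la\Delta,y\ra|+x_a^2+y_a^2\big)$.
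\end{enumerate}
\end{lemma}

\begin{proof}
Expand $x=y+\Delta$. Each of $\phi(x)-\phi(y)$, $Du$ (for a unit vector $u$) and $\rho$ is a bounded linear combination of $O(1)$ elementary tensors with factors of norm at most $2$. Every term has a factor $\Delta$, and every term of $\rho$ has at least two. This proves (a).

For (b), let $\Delta'$ be an independent copy of $\Delta$ and let $\Sigma=\E\Delta\Delta^\top$. For $k\ge2$,
\[
|\E\Delta^{\otimes k}|^2=\E\la\Delta,\Delta'\ra^k\le4^{k-2}\operatorname{Tr}\Sigma^2\le4^{k-2}\cdot2\lambda\,\E|\Delta|^2.
\]
This bounds $\E\rho$. Each term of $\la T,D\mathbf e_a\ra$ is at most $C$ times the Euclidean norm of some $T^{(p)}$ contracted with $\Delta$ in one slot. The square of this norm has mean at most $2\lambda|T|^2$.

For (c), differentiating $\la\phi(x),\phi(y)\ra=\xi(\la x,y\ra)$ gives
\[
\la J(x)\mathbf e_a,J(y)\mathbf e_a\ra=\xi'(\la x,y\ra)+\xi''(\la x,y\ra)x_ay_a.
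\]
Expand the square and use $\la x,y\ra=|y|^2+\la\Delta,y\ra$.
\end{proof}

The next estimate is the only place where we use that the partition is spread.

\begin{lemma}\label{lem:blocks}
For every $\eta>0$ there are $\theta,c_\eta>0$ such that, for large $N$ and any $\theta$-spread partition into $r$ blocks, with probability at least $1-re^{-c_\eta N}$,
\begin{equation}\label{eq:good}
\|G\|_\inj\le C\sqrt N\qquad\text{and}\qquad\max_i\|\Pi_iG\|_\inj\le\eta\sqrt N.
\end{equation}
\end{lemma}

We use two standard facts about relative entropy. The first is the inequality
\begin{equation}\label{eq:DV}
\E_\mu Y\le\KL(\mu\|\mu')+\log\E_{\mu'}e^Y.
\end{equation}
The second is Talagrand's transport inequality \cite{Tal96}. If $\mu$ is a probability measure on $\R^d$ with $\KL(\mu\|\mathsf g)<\infty$, then the Knothe--Rosenblatt map $\mathsf T$ pushes $\mu$ forward to $\mathsf g$ and
\begin{equation}\label{eq:T2}
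\int|w-\mathsf T(w)|^2\de\mu(w)\le2\KL(\mu\|\mathsf g).
\end{equation}
This map is built from conditional distribution functions, so it depends measurably on $\mu$.

\paragraph{Organization.}
Section~\ref{sec:proof} proves Theorem~\ref{thm:main} from two propositions, which are proved in Sections~\ref{sec:restore} and~\ref{sec:parisi}. Section~\ref{sec:algs} deduces Theorems~\ref{thm:stream} and~\ref{thm:tm}. Appendix~\ref{sec:app} proves Lemma~\ref{lem:blocks}.

\section{Proof of Main Impossibility Result}\label{sec:proof}

\subsection{Epochs and Query Spaces}

We will follow a path $x_0,\dots,x_L$ in the unit ball, with $x_{-1}=0$. For $0\le t\le L$ let
\[
\Delta_t=x_t-x_{t-1},\qquad D_t=J(x_t)-J(x_{t-1}),\qquad \rho_t=\phi(x_t)-\phi(x_{t-1})-J(x_{t-1})\Delta_t.
\]
Telescoping and exchanging the order of summation gives
\begin{equation}\label{eq:expand}
\phi(x_L)=\sum_{t=0}^L\big(D_t(x_L-x_t)+\rho_t\big).
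\end{equation}

For $1-r\le e\le L$, \emph{epoch $e$} is the set of steps $I_e=\{e,\dots,e+r-1\}\cap\{0,\dots,L\}$. It belongs to block $j(e)$, and lasts until that player's next turn. Step $t$ lies in the epochs $t-r+1,\dots,t$, one for each block. Given vectors $M_e\in\R^{B_{j(e)}}$ indexed by epochs, we write
\[
M^t=\sum_{e=t-r+1}^tM_e,
\]
and similarly for other letters.

For points $y_0,\dots,y_r$, define the \emph{query space}
\[
W^i(y_0,\dots,y_r)=\operatorname{span}\big\{\Pi_i\phi(y_k),\ \Pi_iJ(y_k)u:\ 0\le k\le r,\ u\in\R^N\big\}.
\]
The projection of $G$ onto this space determines the values and gradients of block $i$ at these points. Set $W_e=W^{j(e)}(x_{e-1},\dots,x_{e+r-1})$, where points with indices outside $\{0,\dots,L\}$ are replaced by $0$.

\subsection{The Two Main Estimates}

The first proposition splits each block, during each epoch, into a known part $M_e$ and a fresh Gaussian part $\Gamma_e$. It holds for every partition.

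\begin{proposition}\label{prop:decomp}
Let $\delta\in(0,1/2)$, $S\ge N\ge4$ and $L^2S\le\delta^2N^2$, and set $\lambda=1/(\delta N)$. Consider a deterministic $(r,P,S)$-protocol with output $\sigma$, and a set $\cS\subseteq\R^\cI$ with $\PP[G\in\cS]\ge e^{-\delta N}$.

There is a probability space, with expectation $\bE$, on which $G$ is a standard Gaussian conditioned on $\cS$. It carries a filtration $(\cF_t)_{0\le t\le L}$ and random vectors $x_t\in\R^N$ and $M_e,\Gamma_e\in\R^{B_{j(e)}}$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The process $(x_t)_{0\le t\le L}$ is an $(\cF_t)$-martingale with $\sqrt Nx_t\in\cK$ and $|x_L-\sigma/\sqrt N|\le2\delta$. For $1\le t\le L$,
\[
\bE[\Delta_t\Delta_t^\top\mid\cF_{t-1}]\preceq2\lambda I.
\]
\item $M_e=0$ for $e\le0$, and $M_e$ is $\cF_e$-measurable for $e\ge1$. For every $t$,
\[
\bE|M^t|^2\le300\,rL^2S\,\delta^{-1}\log(14L/\delta).
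\]
\item For every $t$, the vector $\Gamma^t$ is standard Gaussian in $\R^\cI$ and independent of the $\sigma$-field $\cG_t$ generated by $\cF_t$ and $(\Gamma_e)_{e\le t-r}$.
\item If $w_e\in W_e$ are bounded and $\cF_L$-measurable, then
\[
\Big|\bE\sum_e\la G-M_e-\Gamma_e,w_e\ra\Big|\le5\Big(\delta N\,\bE\sum_e|w_e|^2\Big)^{1/2}.
\]
\end{enumerate}
\end{proposition}

The second proposition bounds the energy that can be extracted from the Gaussian parts.

\begin{proposition}\label{prop:parisi}
For every $\eps>0$ there is $C_\eps=C(\xi,h,\eps)$ such that, in the setting of Proposition~\ref{prop:decomp}, the vector $Z=\sum_{t=0}^LD_t^\top\Gamma^t$ satisfies
\[
\frac1{\sqrt N}\bE\la h\one+Z,x_L\ra\le\ALG+\frac\eps4+C_\eps L^2\sqrt\lambda.
\]
\end{proposition}

\subsection{Completion of the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We will choose small constants $\eta$, $\delta$ and $c$, in this order. The constant $\eta$ depends only on $(\xi,h,\eps)$ and determines $\theta$ through Lemma~\ref{lem:blocks}. We require $c\le\min(\delta,c_\eta)/2$ and $r^2c\le\delta^2$. Replacing $S$ by $S+N$, we may assume
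\begin{equation}\label{eq:params}
S\ge N,\qquad P^4S\le cN^2,\qquad P^4\le cN,\qquad L^2S\le\delta^2N^2.
\end{equation}

Suppose a protocol succeeds with probability greater than $e^{-cN}$. By fixing its seed we may take it to be deterministic. Let $\cS$ be the set of $G$ for which \eqref{eq:good} holds and $H_N(\sigma)/N\ge\ALG+\eps$. For large $N$ it has probability at least $e^{-\delta N}$, so Proposition~\ref{prop:decomp} applies. By (i), \eqref{eq:H} and Lemma~\ref{lem:taylor}(a),
\begin{equation}\label{eq:lower}
\frac1{\sqrt N}\bE\big[h\la\one,x_L\ra+\la G,\phi(x_L)\ra\big]\ge\ALG+\eps-C\delta.
\end{equation}
Since $x_t$ is a martingale in the unit ball, $\sum_{t=0}^L\bE|\Delta_t|^2\le1$.

We regroup \eqref{eq:expand} by epochs, setting aside the higher-order term of the current speaker:
\[
\phi(x_L)=\sum_{t=0}^L\Pi_{j(t)}\rho_t+\sum_ew_e,\qquad
w_e=\Pi_{j(e)}\sum_{t\in I_e}\big(D_t(x_L-x_t)+1_{t\ne e}\,\rho_t\big).
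\]
Note that $w_e\in W_e$. We bound four contributions to $\bE\la G,\phi(x_L)\ra$.

\smallskip\noindent\emph{The speaker's block.}
By \eqref{eq:good} and Lemma~\ref{lem:taylor}(a),
\[
\bE\sum_t\la G,\Pi_{j(t)}\rho_t\ra\le C\eta\sqrt N.
\]

\smallskip\noindent\emph{The coupling error.}
Each epoch has at most $r$ steps, and the blocks are orthogonal. By Cauchy--Schwarz and Lemma~\ref{lem:taylor}(a), $\sum_e|w_e|^2\le Cr\sum_t|\Delta_t|^2$. Hence (iv) gives
\[
\bE\sum_e\la G-M_e-\Gamma_e,w_e\ra\le C\sqrt{r\delta N}.
\]

\smallskip\noindent\emph{The known part.}
We have
\[
\sum_e\la M_e,w_e\ra=\sum_t\la D_t^\top M^t,x_L-x_t\ra+\sum_t\la M^t-M_t,\rho_t\ra.
\]
The first sum has mean zero, because $D_t^\top M^t$ is $\cF_t$-measurable. In the second sum, $M^t-M_t$ vanishes for $t=0$. For $t\ge1$ it is $\cF_{t-1}$-measurable and has norm at most $|M^t|$. Apply Lemma~\ref{lem:taylor}(b) conditionally on $\cF_{t-1}$, and then (ii) and \eqref{eq:params}:
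\begin{align*}
\bE\sum_e\la M_e,w_e\ra&\le C\sqrt\lambda\sum_{t=1}^L\big(\bE|M^t|^2\;\bE|\Delta_t|^2\big)^{1/2}\\
&\le C\Big(\frac{rL^3S\log(14L/\delta)}{\delta^2N}\Big)^{1/2}
\le\frac{Cr^2}\delta\sqrt{c\log(14r/\delta)}\,\sqrt N.
\end{align*}
The last step uses $L=rP$ and $\log(14rP/\delta)\le P\log(14r/\delta)$.

\smallskip\noindent\emph{The Gaussian part.}
The vectors $D_tx_t$ and $\rho_t$ are $\cF_t$-measurable, so by (iii) their inner products with $\Gamma^t$ and $\Gamma^t-\Gamma_t$ have mean zero. Therefore
\[
\bE\sum_e\la\Gamma_e,w_e\ra=\bE\sum_t\la\Gamma^t,D_tx_L\ra=\bE\la Z,x_L\ra.
\]

\smallskip
Add these four bounds and apply Proposition~\ref{prop:parisi}, noting that $L^2\sqrt\lambda\le r^2\sqrt{c/\delta}$. Comparison with \eqref{eq:lower} gives
\[
\frac{3\eps}4\le C\eta+C\big(\delta+\sqrt{r\delta}\big)+\frac{Cr^2}\delta\sqrt{c\log(14r/\delta)}+C_\eps r^2\sqrt{c/\delta}.
\]
This is false once $\eta$, then $\delta$, and then $c$ are small enough.
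\end{proof}

\section{Restoring Gaussianity}\label{sec:restore}

In this section we prove Proposition~\ref{prop:decomp}. We extend the protocol to a procedure that produces a public \emph{record}, and we run this procedure under two laws. Under the reference law $\bQ$, the vector $G$ is standard Gaussian and all coins are independent of $G$. Under the law $\bP$ of the proposition, $G$ is conditioned on $\cS$ and some coins are biased by the final output. The procedure is the same function of $G$ and the coins in both cases.

Set
\[
\kappa=\frac{\delta N}L,\qquad\iota=\frac\delta{L+1}.
\]
The hypotheses give $L\le\delta\sqrt N$, so $\kappa\ge2$. Let $\mathcal X$ be the set of points of the lattice $(\iota/\sqrt N)\mathbb Z^N$ in the unit ball. Comparing volumes shows that $|\mathcal X|\le(7/\iota)^N$. Let $\cW_i$ be the family of spaces $W^i(y_0,\dots,y_r)$ with all $y_k\in\mathcal X$. This family has $K\le|\mathcal X|^{r+1}$ members, each of dimension at most $d=(r+1)(N+1)$.

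\subsection{Announcements by the Players}

Every entry of the record will be a coin or a function of the earlier record and a single block. Under $\bQ$, the blocks therefore remain independent given the record.

More precisely, each block has a \emph{state} $(U,A)$ determined by the record. Here $U\subseteq\R^{B_i}$ is a subspace such that $\Pi_UG$ is known from the record, and $A$ is a measurable subset of the orthogonal complement $U^\perp$ in $\R^{B_i}$. Under $\bQ$ and given the record, the \emph{hidden parts} $\Pi_{U^\perp}G$ of the blocks are independent, with laws $\mathsf g(\,\cdot\mid A)$. We call $\mu=\mathsf g(A)\in(0,1]$ the \emph{mass} of the state. Initially $U=\{0\}$, $A=\R^{B_i}$ and $\mu=1$.

For a subspace $W\subseteq\R^{B_i}$, let $W'=(U+W)\cap U^\perp$. For $w\in W'$ and $A\subseteq U^\perp$, define the slice
\[
A_w=\{z\in(U+W)^\perp:\ w+z\in A\}.
\]
A player can perform three operations. Each preserves the description above, by Fubini's theorem, and changes only that player's state. We write $\mu'$ for the new mass.

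\paragraph{Message.}
The player writes its next message in the original protocol. The set $A$ is restricted to the hidden parts consistent with the message. There are at most $2^S$ possibilities, so
\begin{equation}\label{eq:msg}
\E_\bQ[\mu/\mu'\mid\text{record}]\le2^S.
\end{equation}

\paragraph{Query.}
Given $W\in\cW_i$ determined by the record, the player announces $w=\Pi_{W'}G$. The new state is $(U+W,A_w)$. The conditional $\bQ$-density of $w$ with respect to $\mathsf g$ is $\varrho(w)=\mathsf g(A_w)/\mu=\mu'/\mu$. Hence
\begin{equation}\label{eq:qry}
\E_\bQ[\mu/\mu'\mid\text{record}]\le1.
\end{equation}

\paragraph{Restoration.}
List the members of $\cW_i$ as $W^{(1)},\dots,W^{(K)}$. One \emph{round} of restoration starts from $A^{(1)}=A$ and defines, for $k=1,\dots,K$,
\begin{align*}
V_k&=\big\{w\in(W^{(k)})':\ \mathsf g(A^{(k)}_w)>e^\kappa\mu\big\},\\
A^{(k+1)}&=\big\{z\in A^{(k)}:\ \Pi_{(W^{(k)})'}z\notin V_k\big\}.
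\end{align*}
There are two possible outcomes.
\begin{itemize}
\item The hidden part lies in $A^{(k)}\setminus A^{(k+1)}$ for some $k$. The player announces $k$ and $w=\Pi_{(W^{(k)})'}G$. The new state is $(U+W^{(k)},A^{(k)}_w)$, whose mass exceeds $e^\kappa\mu$. Another round then begins.
\item The hidden part lies in $A^{(K+1)}$. The player announces that it stops. The new state is $(U,A^{(K+1)})$. Its mass is $\pi\mu$, where $\pi$ is the conditional $\bQ$-probability of stopping in this round.
\end{itemize}
Masses never exceed $1$, so restoration terminates.

\begin{lemma}\label{lem:restore}
Let $\nu$ be the number of rounds before the one in which restoration stops, and let $\pi$ be the stopping probability of the last round.
\begin{enumerate}[label=(\alph*)]
\item In the final state, every query $W\in\cW_i$ has density $\varrho\le e^\kappa/\pi$.
\item Given the record at the start of restoration, $\E_\bQ[2^{-\nu-1}/\pi]\le1$.
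\end{enumerate}
\end{lemma}

\begin{proof}
Consider the last round and $W=W^{(k)}$. If $w\in V_k$, then $A^{(K+1)}_w$ is empty. Otherwise it is contained in $A^{(k)}_w$, which has measure at most $e^\kappa\mu$. Dividing by the final mass $\pi\mu$ proves (a).

A round that is reached stops with conditional probability $\pi$. So $\E_\bQ[1_{\nu=m}/\pi]\le1$ for each $m\ge0$. Multiplying by $2^{-m-1}$ and summing proves (b).
\end{proof}

\subsection{Pinning and Rounding}

The target of the observer is $x^*=(1-\delta)\sigma/\sqrt N$. It is a function of the messages, so it takes finitely many values.

\paragraph{Pinning.}
Let $m$ and $\Sigma$ be the mean and covariance of $x^*$ under $\bP$, given the current record. If the top eigenvalue $s$ of $\Sigma$ is at most $\lambda$, pinning ends. Otherwise choose a corresponding unit eigenvector $u$ measurably, and append a coin $b\in\{-1,1\}$ to the record. Under $\bQ$ the coin is fair. Under $\bP$ it has conditional mean
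\[
\bE[b\mid G,\text{record}]=\tfrac12\la u,x^*-m\ra\in[-1,1].
\]
Then repeat. This defines $\bP$ recursively. At the start of each pinning phase we fix a version of the conditional law of $x^*$, defined on all records, and afterwards we update it by Bayes' rule. The same functions of the record are used under $\bQ$.

Given the record alone, $b$ is fair under both laws. By Bayes' rule, the new mean is $m+b\Sigma u/2=m+bsu/2$. Thus $m$ makes martingale steps of length greater than $\lambda/2$ inside the unit ball, and pinning ends almost surely under both laws.

\paragraph{Rounding.}
Let $m_t$ be the conditional mean of $x^*$ after the pinning phase of turn $t$, and let $m_{-1}=0$. Round each coordinate of $m_t-m_{t-1}$ to one of the two adjacent multiples of $\iota/\sqrt N$, independently and without bias. This uses fresh public coins, which have the same law under $\bP$ and $\bQ$. Call the result $\Delta_t$, and set $x_t=x_{t-1}+\Delta_t$. Then
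\begin{equation}\label{eq:round}
\|x_t-m_t\|_\infty\le(L+1)\iota/\sqrt N=\delta/\sqrt N.
\end{equation}
Since $\sqrt Nm_t\in(1-\delta)\cK$, it follows that $\sqrt Nx_t\in\cK$ and $x_t\in\mathcal X$. In particular $W_e\in\cW_{j(e)}$.

\subsection{The Procedure and Its Entropy}

Turn $0$ consists of pinning and rounding. Each turn $t=1,\dots,L$ consists of five stages.
\begin{enumerate}
\item Player $j(t)$ answers the query $W_{t-r}$. We say that this \emph{closes} epoch $t-r$.
\item The player writes its message.
\item The player performs restoration. Let $\nu_t,\pi_t$ be as in Lemma~\ref{lem:restore}, let $U_t$ be the resulting subspace, and set $M_t=\Pi_{U_t}G$.
\item The observer performs pinning.
\item The observer performs rounding, which defines $x_t$.
\end{enumerate}
Turns $L+1,\dots,L+r$ consist of stage 1 only. For $e\le0$ set $U_e=\{0\}$ and $M_e=0$. Let $\cF_t$ be generated by the record at the end of turn $t$.

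Let $\cD$ be the relative entropy of $\bP$ with respect to $\bQ$, as joint laws of $G$ and the coins. Let $\bar\nu=\sum_{t=1}^L\nu_t$.

\begin{lemma}\label{lem:entropy}
The following bounds hold:
\[
\cD\le2\delta N,\qquad
\bE\bar\nu\le\frac{8L^2S}{\delta N}\le8\delta N,\qquad
\bE\sum_{t=1}^L\log\frac1{\pi_t}\le9\delta N.
\]
\end{lemma}

\begin{proof}
Conditioning on $\cS$ contributes at most $\delta N$ to $\cD$. A coin with mean $\beta$ has relative entropy at most $\beta^2$ with respect to a fair coin. Given the record, a pinning coin therefore contributes at most $s/4\le(s/2)^2/\lambda$ in expectation. Here $s/2$ is the length of the step that the coin causes in the conditional mean of $x^*$. These are increments of a single $\bP$-martingale in the unit ball, so their squared lengths have expected sum at most $1$. By the chain rule, $\cD\le\delta N+1/\lambda=2\delta N$.

Next define
\[
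Y=\sum_{\text{messages}}\log\frac\mu{2^S\mu'}+\sum_{\text{closing queries}}\log\frac\mu{\mu'}+\sum_{t=1}^L\log\frac{2^{-\nu_t-1}}{\pi_t}.
\]
By \eqref{eq:msg}, \eqref{eq:qry} and Lemma~\ref{lem:restore}(b), $\E_\bQ e^Y\le1$. So $\bE Y\le\cD$ by \eqref{eq:DV}.

Each mass starts at $1$ and ends at most $1$. Hence the sum of $\log(\mu/\mu')$ over all changes of state is nonnegative. The restoration rounds that do not stop contribute at most $-\kappa\bar\nu$ to this sum, and those that stop contribute $\sum_t\log(1/\pi_t)$. Therefore
\[
Y\ge(\kappa-\log2)\bar\nu-L(S+1)\log2.
\]
Since $\kappa\ge2$ and $S\ge N$, we obtain $\frac\kappa2\bE\bar\nu\le2\delta N+L(S+1)\log2\le4LS$. This proves the second bound.

Finally, apply \eqref{eq:DV} to the last sum in $Y$ alone. This gives
\[
\bE\sum_t\log(1/\pi_t)\le\cD+(\bE\bar\nu+L)\log2\le2\delta N+9\delta N\log2\le9\delta N.\qedhere
\]
\end{proof}

Let $\cR_e$ be the record just before epoch $e$ is closed. Let $W_e'=(U_e+W_e)\cap U_e^\perp$, and let $z_e=\Pi_{W_e'}G$ be the answer to the closing query. The next lemma shows that the answers are almost Gaussian under $\bP$, even though the queries were chosen with the help of the final output.

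\begin{lemma}\label{lem:fresh}
$\displaystyle\sum_e\bE\,\KL\big(\bP(z_e\in\cdot\mid\cR_e)\,\big\|\,\mathsf g\big)\le12\delta N$.
\end{lemma}

\begin{proof}
The state of block $j(e)$ does not change during epoch $e$, and $W_e\in\cW_{j(e)}$ is determined by $\cR_e$. By Lemma~\ref{lem:restore}(a), the $\bQ$-law of $z_e$ given $\cR_e$ has density $\varrho_e\le e^\kappa/\pi_e$ when $e\ge1$. When $e\le0$ this density is $1$. The term indexed by $e$ equals
\[
\bE\,\KL\big(\bP(z_e\in\cdot\mid\cR_e)\,\big\|\,\bQ(z_e\in\cdot\mid\cR_e)\big)+\bE\log\varrho_e(z_e).
\]
The record $\cR_{e+1}$ contains $\cR_e$ and $z_e$. By the chain rule, the first summands add up to at most $\cD$. The second summands add up to at most $L\kappa+\bE\sum_t\log(1/\pi_t)$. Now use $L\kappa=\delta N$ and Lemma~\ref{lem:entropy}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:decomp}}

\begin{proof}[Proof of (i)]
The rounding coins carry no information about $G$, so $m_t=\bE[x^*\mid\cF_t]$. Rounding is unbiased, so $x_t$ is a martingale too. The messages determine $x^*$, so $m_L=x^*$, and \eqref{eq:round} gives $|x_L-\sigma/\sqrt N|\le2\delta$.

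For $t\ge1$, the conditional covariance of $m_t-m_{t-1}$ given $\cF_{t-1}$ is dominated by that of $x^*$. The latter is at most $\lambda I$ after pinning. The rounding errors are centered and conditionally independent, with variances at most $1/N\le\lambda$. Adding the two covariances proves (i).
\end{proof}

\begin{proof}[Proof of (ii)]
Measurability is clear from the procedure. Let $\bar U$ be the direct sum of the final subspaces of all blocks. Subspaces only grow, so $|M^t|\le|\Pi_{\bar U}G|$. The space $\bar U$ is a sum of $\ell=\bar\nu+L+r$ members of $\bigcup_i\cW_i$.

For each fixed $k$ there are at most $(rK)^k$ sums of $k$ such members. Each such sum $U$ has dimension at most $kd$, so $\E_\bQ\exp(|\Pi_UG|^2/4)\le2^{kd/2}$. Summing over all possibilities gives
\[
\E_\bQ\exp\Big(\tfrac14|\Pi_{\bar U}G|^2-\ell\big(d+\log(2rK)\big)\Big)\le\sum_{k\ge1}2^{-k}=1.
\]
We have $d+\log(2rK)\le7rN\log(14L/\delta)$, and Lemma~\ref{lem:entropy} gives $\bE\ell\le10L^2S/(\delta N)$. By \eqref{eq:DV},
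\[
\bE|\Pi_{\bar U}G|^2\le8\delta N+280\,rL^2S\,\delta^{-1}\log(14L/\delta),
\]
which proves (ii).
\end{proof}

\begin{proof}[Proof of (iii) and (iv)]
Apply \eqref{eq:T2} to the $\bP$-law of $z_e$ given $\cR_e$. We obtain $\tilde z_e\in W_e'$, a function of $(\cR_e,z_e)$, which is standard Gaussian in $W_e'$ given $\cR_e$. By Lemma~\ref{lem:fresh},
\begin{equation}\label{eq:couple}
\bE\sum_e|z_e-\tilde z_e|^2\le24\delta N.
\end{equation}
Enlarge the probability space with independent standard Gaussian vectors $g_e\in\R^{B_{j(e)}}$, independent of everything above. Set
\[
\Gamma_e=\tilde z_e+(I-\Pi_{W_e'})g_e.
\]
Given $\cR_e$ and $(g_{e'})_{e'<e}$, the vector $\Gamma_e$ is standard Gaussian in $\R^{B_{j(e)}}$. These conditioning variables determine every $\Gamma_{e'}$ with $e'<e$. They also determine the record up to the end of turn $t$ for every $t<e+r$. Applying this successively to $e=t-r+1,\dots,t$ proves (iii).

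For (iv), note that $w_e\in U_e\oplus W_e'$ and $M_e=\Pi_{U_e}G$. Hence $\la G-M_e,w_e\ra=\la z_e,w_e\ra$. The term of $\Gamma_e$ involving $g_e$ is centered given the entire record. Therefore
\[
\bE\la G-M_e-\Gamma_e,w_e\ra=\bE\la z_e-\tilde z_e,w_e\ra.
\]
Now use Cauchy--Schwarz and \eqref{eq:couple}.
\end{proof}

\section{Upper Bound by the Parisi Functional}\label{sec:parisi}

In this section we prove Proposition~\ref{prop:parisi}. The following lemma treats the spherical and Ising models together. Its part (c) is the easy half of the Auffinger--Chen representation.

\begin{lemma}\label{lem:phi}
For every $\eps>0$ there are a step function $\zeta\ge0$ and a function $\Phi:[0,1]\times\R\to\R$, with $\partial_{xx}\Phi$ bounded, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\Phi(0,h)-\frac12\int_0^1t\xi''(t)\zeta(t)\de t\le\ALG+\eps/4$.
\item $\sum_{a=1}^N\Phi(1,X_a)\ge\la\sigma,X\ra$ for all $\sigma\in\cK$ and $X\in\R^N$.
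\item Let $0\le s\le t\le1$, $v=\xi'(t)-\xi'(s)$ and $b=\int_s^t\xi''\zeta$. For $x,u\in\R$ and $g\sim\mathcal N(0,1)$,
\[
\E\,\Phi(t,x+bu+\sqrt v\,g)\le\Phi(s,x)+\tfrac12bu^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the Ising case, choose $\zeta$ with $\Par^{\rm Is}(\zeta)\le\ALG+\eps/8$. Let $\Phi$ solve \eqref{eq:pde} with
\[
\Phi(1,x)=\beta^{-1}\log(2\cosh\beta x)\ge|x|,\qquad\beta=8/\eps.
\]
This gives (b). On an interval $[s,t)$ where $\zeta$ equals a constant $z$, the Cole--Hopf formula reads
\[
\Phi(s,x)=z^{-1}\log\E\exp\big(z\Phi(t,x+\sqrt v\,g)\big),
\]
interpreted as an expectation if $z=0$. This operation does not increase uniform distances. So $|\Phi-\Phi_\zeta|\le\beta^{-1}\log2$, which gives (a). It also preserves the bound $|\partial_x\Phi|\le1$, and increases $\sup|\partial_{xx}\Phi|$ by at most $z$. Thus $\partial_{xx}\Phi$ is bounded.

In the spherical case, choose $(B,\zeta)$ with $\Par^{\rm Sp}(B,\zeta)\le\ALG+\eps/4$, and set
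\[
\Phi(t,x)=\frac{x^2}{2B_\zeta(t)}+\frac12\int_t^1\frac{\xi''(q)}{B_\zeta(q)}\de q+\frac B2.
\]
This function solves \eqref{eq:pde} and has bounded second derivative in $x$. Integration by parts gives $B-\int_0^1t\xi''(t)\zeta(t)\de t=\int_0^1B_\zeta(t)\de t$, so the left side of (a) equals $\Par^{\rm Sp}(B,\zeta)$. Part (b) follows from $|X|^2/(2B)+BN/2\ge\sqrt N|X|$.

For (c), start from $x$ at time $s$ and run the diffusion with drift $\xi''\zeta u$ and diffusion coefficient $\sqrt{\xi''}$. By It\^o's formula and \eqref{eq:pde}, the drift of $\Phi$ along this process is
\[
\xi''\zeta\big(u\,\partial_x\Phi-\tfrac12(\partial_x\Phi)^2\big)\le\tfrac12\xi''\zeta u^2.
\]
Integrating from $s$ to $t$ proves (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:parisi}]
Fix $\zeta$ and $\Phi$ from Lemma~\ref{lem:phi}. The constant $C_\eps$ may depend on them.

\smallskip\noindent\emph{The clock.}
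Let $q_{-1}=0$ and $q_t=\max_{s\le t}|x_s|^2$. Let $\omega=2\sum_{t=1}^L|\la\Delta_t,x_{t-1}\ra|$. Since $|x_t|^2-|x_{t-1}|^2\ge2\la\Delta_t,x_{t-1}\ra$, Proposition~\ref{prop:decomp}(i) gives
\begin{equation}\label{eq:clock}
0\le q_t-|x_t|^2\le\omega,\qquad\bE\omega\le2L\sqrt{2\lambda}.
\end{equation}

We add one artificial step to reach the boundary. Using fresh randomness, choose $x_{L+1}$ with conditional mean $x_L$, such that $|x_{L+1}|=1$ and $\sqrt Nx_{L+1}\in\cK$. In the Ising case, use unbiased rounding to the corners. In the spherical case, add a vector orthogonal to $x_L$ with a random sign. Set $q_{L+1}=1$.

For $0\le t\le L+1$ let
\[
v_t=\xi'(q_t)-\xi'(q_{t-1}),\qquad b_t=\int_{q_{t-1}}^{q_t}\xi''\zeta.
\]
Let $Y_t=D_t^\top\Gamma^t$ for $t\le L$, and let $Y_{L+1}$ be $\sqrt{v_{L+1}}$ times an independent standard Gaussian vector. Define
\[
X_{-1}=h\one,\qquad X_t=X_{t-1}+Y_t+b_t\sqrt Nx_t,\qquad\Psi_t=\frac1N\sum_{a=1}^N\bE\,\Phi(q_t,X_{t,a}).
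\]

\smallskip\noindent\emph{One step.}
We claim that for $0\le t\le L+1$,
\begin{equation}\label{eq:step}
\Psi_t\le\Psi_{t-1}+\tfrac12\bE\big[b_t|x_t|^2\big]+C_\eps L\sqrt\lambda.
\end{equation}
For $t=L+1$ this is immediate from Lemma~\ref{lem:phi}(c).

For $t\le L$, condition on $\cG_t$. The vectors $\Gamma_e$ with $e\le t-r$ are then fixed, and $\Gamma_e=\Pi_{j(e)}\Gamma^t$ for $t-r<e\le t$. So $X_{t-1}$ is the sum of a $\cG_t$-measurable vector and $R_t^\top\Gamma^t$, where
\[
R_t=\sum_{s=\max(0,\,t-r+1)}^{t-1}\ \sum_{e=t-r+1}^s\Pi_{j(e)}D_s.
\]
We have $R_0=0$. For $t\ge1$, the matrix $R_t$ is $\cF_{t-1}$-measurable and $\|R_t\|_{\rm op}\le Cr$.

By Proposition~\ref{prop:decomp}(iii), $X_{t,a}$ is conditionally Gaussian with variance $|(R_t+D_t)\mathbf e_a|^2$. Replace $Y_{t,a}$ by an independent $\mathcal N(0,v_t)$ variable. This preserves the conditional mean of $X_{t,a}$, and changes its conditional variance by at most
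\[
\epsilon_{t,a}=2|\la R_t\mathbf e_a,D_t\mathbf e_a\ra|+\big||D_t\mathbf e_a|^2-v_t\big|.
\]
By the heat equation, the conditional mean of $\Phi(q_t,X_{t,a})$ changes by at most $\frac12\|\partial_{xx}\Phi\|_\infty\epsilon_{t,a}$. After the replacement we may apply Lemma~\ref{lem:phi}(c) with $x=X_{t-1,a}$ and $u=\sqrt Nx_{t,a}$.

It remains to bound the error. By Lemma~\ref{lem:taylor}(b), applied conditionally on $\cF_{t-1}$, the first term of $\epsilon_{t,a}$ has mean at most $Cr\sqrt\lambda$. By Lemma~\ref{lem:taylor}(c) and \eqref{eq:clock}, the second term is $O(\omega+x_{t,a}^2+x_{t-1,a}^2)$. Since $r\le L$ and $1/N\le\sqrt\lambda$,
\[
\frac1N\sum_a\bE\epsilon_{t,a}\le C\big(r\sqrt\lambda+\bE\omega+1/N\big)\le CL\sqrt\lambda.
\]
This proves \eqref{eq:step}.

\smallskip\noindent\emph{Conclusion.}
Let $\Theta=\bE\sum_{t=0}^{L+1}b_t|x_t|^2$. Summing \eqref{eq:step} gives
\[
\Psi_{L+1}\le\Phi(0,h)+\tfrac12\Theta+C_\eps L^2\sqrt\lambda.
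\]
In the other direction, $b_t$ is a function of $x_0,\dots,x_t$, so the martingale property gives $\bE[b_t\la x_{L+1},x_t\ra]=\bE[b_t|x_t|^2]$. By Lemma~\ref{lem:phi}(b),
\[
\Psi_{L+1}\ge\frac1{\sqrt N}\bE\la x_{L+1},X_{L+1}\ra=\frac1{\sqrt N}\bE\la h\one+Z,x_L\ra+\Theta.
\]
Hence
\[
\frac1{\sqrt N}\bE\la h\one+Z,x_L\ra\le\Phi(0,h)-\tfrac12\Theta+C_\eps L^2\sqrt\lambda.
\]
Finally, \eqref{eq:clock} shows that $|x_t|^2\ge q-\omega$ for every $q\in[q_{t-1},q_t]$. These intervals cover $[0,1]$, so
\[
\Theta\ge\int_0^1q\,\xi''(q)\zeta(q)\de q-C_\eps L\sqrt\lambda.
\]
Lemma~\ref{lem:phi}(a) completes the proof.
\end{proof}

\section{Memory-Bounded Algorithms Are Protocols}\label{sec:algs}

Let $\theta$ be given by Theorem~\ref{thm:main}. Fix an integer $r\ge2/\theta$, and set $k=\lceil n/r\rceil$.

\begin{lemma}\label{lem:orders}
For large $N$, any $k$ consecutive coefficients in the diagonal order meet each line in at most $2N/r$ entries. The same holds for the random order with probability at least $1-e^{-N/(3r^2)}$.
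\end{lemma}

\begin{proof}
Each residue class of the index sum contains $n/N$ coefficients, and exactly one entry of each line. In the diagonal order, $k$ consecutive coefficients meet at most $N/r+3$ classes.

In the random order, the size of the intersection of a given interval and a given line is hypergeometric, with $N$ draws and mean at most $3N/(2r)$. By Hoeffding's inequality it exceeds $2N/r$ with probability at most $e^{-N/(2r^2)}$. There are only polynomially many intervals and lines.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Condition on an order satisfying the conclusion of Lemma~\ref{lem:orders}, and cut the stream into $r$ intervals of length at most $k$. This partition is $\theta$-spread. In each turn, the player runs the algorithm through its interval and writes the resulting state. This is an $(r,P,S)$-protocol with the same output. Apply Theorem~\ref{thm:main}, and decrease $c$ to absorb the exceptional orders.
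\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tm}]
Condition on the order as before. For each offset $o\in\{0,\dots,k-1\}$, cut the input after every position congruent to $o$ modulo $k$. This gives a $\theta$-spread partition into $r+1$ intervals, some possibly empty. Every move crosses a cut for exactly one offset. So each run has an offset with at most $Pn/k\le rP$ crossings.

For a fixed offset, simulate the algorithm as follows. The player whose interval contains the current position runs the algorithm until it leaves the interval or halts. It then writes the state, the position and the time, using $S+O(\log N)$ bits. The other players repeat the previous message. A run with at most $rP$ crossings finishes within $rP+1$ rounds of turns. If the run has not finished by then, the protocol outputs $0$.

This is an $(r+1,\,rP+1,\,S+N)$-protocol for large $N$. Whenever the algorithm succeeds, one of these $k$ protocols succeeds. Apply Theorem~\ref{thm:main} to each of them and take a union bound, decreasing $c$ as needed.
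\end{proof}

\appendix
\section{Bounds on the Norms of Blocks}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Fix $p$. The unit sphere of $\R^N$ has a $1/(2p)$-net of size at most $(5p)^N$. By multilinearity, the injective norm of a $p$-tensor is at most twice its maximum over $p$-tuples from this net. The Gaussian tail bound and a union bound give $\|G\|_\inj\le C\sqrt N$ with probability at least $1-e^{-N}$.

Now fix a block $B$, and let $T$ be the restriction of $G^{(p)}$ to $B$. Write each net vector as $u=u^\flat+u^\sharp$, where $u^\flat$ keeps the coordinates of absolute value at most $\theta^{-1/4}N^{-1/2}$. Then $u^\sharp$ has at most $\sqrt\theta N$ nonzero coordinates. Expand $\la T,u_1\otimes\dots\otimes u_p\ra$ into $2^p$ terms.

Consider a term with a factor $u_k^\flat$. Compute its variance by summing first over the $k$-th index. Each line meets $B$ in at most $\theta N$ entries, so the variance is at most
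\[
\theta N\cdot\theta^{-1/2}N^{-1}=\sqrt\theta.
\]
Over all tuples from the net there are $e^{O(N)}$ such terms. With probability at least $1-e^{-N}$, all of them are at most $C\theta^{1/4}\sqrt N$ in absolute value.

The remaining term has only sparse factors. It is bounded by the injective norm of $T$ restricted to some product $A_1\times\dots\times A_p$ with $|A_k|=\lfloor\sqrt\theta N\rfloor$. Take a union bound over these sets, and over $1/(2p)$-nets of the corresponding spheres. This involves $\exp(O(\sqrt\theta\log(1/\theta)N))$ Gaussian variables of variance at most $1$. For small $\theta$ and large $N$, all of them are at most $2\theta^{1/5}\sqrt N$ in absolute value, with probability at least $1-\exp(-\theta^{2/5}N)$.

Thus $\|T\|_\inj\le C\theta^{1/5}\sqrt N$ outside an event of exponentially small probability. Choose $\theta$ so that $C\theta^{1/5}\le\eta$, and take a union bound over $p$ and the blocks.
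\end{proof}

\end{document}
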